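\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\tr}{Tr}
\newcommand{\cpsd}{\mathcal{CS}_+}
\newcommand{\hs}{\mathcal{CS}_+^\infty}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\earrow}{\xrightarrow{*}}
\newcommand{\iarrow}{\xrightarrow{\infty}}
\newcommand{\qedn}{\qed\vspace{.2cm}}

\title{Conic Homomorphisms in Infinite Dimension:\\ Spatial Quantum Correlations Are Not Borel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Replacing matrices by Hilbert--Schmidt operators in the definition of the completely positive semidefinite cone gives a cone which describes the set $C_{qs}$ of correlations obtainable from a state in a tensor product of arbitrary Hilbert spaces. We show that, for all large enough sizes, neither this cone nor $C_{qs}$ is a Borel set. Moreover, deciding whether either of them meets a given rational affine subspace is $\Sigma^1_1$-complete, and so lies beyond the whole arithmetical hierarchy. We also prove that it is $\Sigma^0_2$-complete to decide whether a nonlocal game has a perfect tensor product strategy, or whether there is an entanglement-assisted homomorphism between two graphs when the entanglement may be infinite dimensional. In particular, there is a classical channel which can send more messages without error using a state of infinite Schmidt rank than using any state of finite Schmidt rank.
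\end{abstract}

\section{Introduction}

A homomorphism from a graph $X$ to a graph $Y$ is a map between their vertex sets that preserves adjacency, which we write as $\sim$. Building on~\cite{LP}, Roberson~\cite{Roberson} expressed the existence of such a map as the feasibility of a conic program, which comes in a strong and a weak form. Over the completely positive semidefinite cone $\cpsd$ these describe quantum and entanglement-assisted homomorphisms. He asked whether the two forms agree, whether the cone is closed, and how its elements might be described. All three questions concern the entangled states needed to produce a given behaviour, and in this paper we study them with no restriction on the state.

For finite dimensional states a great deal is now known. In~\cite{Slofstra19} it was shown that the set $C_q$ of finite dimensional quantum correlations is not closed, and so neither is $\cpsd$ (see also~\cite{DPP}). In~\cite{Lalonde}, Lalonde found a game that can be won perfectly, but not with a maximally entangled state. Man\v{c}inska~\cite{Mancinska} then gave a more transparent example and converted it into a channel, which separates the strong and weak programs. Many of the associated decision problems are undecidable~\cite{Slofstra19,JNVWY,FMS,MNY}. Still, these problems lie in the first two levels of the arithmetical hierarchy, and the sets involved are topologically simple. The set $C_q$ is a countable union of compact sets, while its closure $C_{qa}$ and the commuting operator set $C_{qc}$ are compact.

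The remaining standard model is the textbook one, in which two parties share a vector in a tensor product of Hilbert spaces of any dimension. Its correlations are called \emph{spatial}, and they form a set $C_{qs}$ lying strictly between $C_q$ and $C_{qa}$~\cite{CS,Slofstra19}. The corresponding cone, which we denote $\hs$, consists of the Gram matrices of positive Hilbert--Schmidt operators. One might expect these sets to resemble the two between which they are squeezed. Our main result, Theorem~\ref{thm:borel}, is that they are not even Borel. Thus they cannot be built from continuous inequalities by countable unions and intersections, however often these are iterated. Feasibility of a conic program over them is $\Sigma^1_1$-complete (Theorem~\ref{thm:sigma11}), and some spatial correlations require infinite entanglement entropy (Corollary~\ref{cor:entropy}).

For games and homomorphisms we find the exact complexity as well. Deciding whether a game can be won perfectly is $\Sigma^0_1$-complete for $C_q$~\cite{Slofstra19,JNVWY}, $\Pi^0_1$-complete for $C_{qc}$~\cite{Slofstra20}, and $\Pi^0_2$-complete for $C_{qa}$~\cite{MNY}. We will see in Theorem~\ref{thm:sigma2} that it is $\Sigma^0_2$-complete for $C_{qs}$, and that the same holds for weak $\hs$-homomorphisms. In~\cite{CS}, Coladangelo and Stark gave a correlation that needs infinite Schmidt rank. Theorem~\ref{thm:infinite} gives a game, and a zero-error communication task, which need it in order to be performed perfectly. We know of no earlier examples.

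The proofs use neither group theory nor interactive proofs. Our starting point is the flagged magic square of~\cite{Mancinska}, which forces two Schmidt coefficients to have ratio $\sqrt2$. We turn it into a device which transports data from each Schmidt coefficient $\lambda$ to $\lambda/\sqrt2$, giving an infinite ladder like that of~\cite{CS}, and we run a computation down this ladder. Since a state has a largest Schmidt coefficient, every step of the computation can be traced back to its beginning. This lets a single linear equation say that the computation passes infinitely many tests, while the choice of strategy supplies a quantifier over infinite sequences.

\section{Spatial Correlations and Nonlocal Games}

We begin with a normal form for spatial correlations. Suppose Alice and Bob share a vector with Schmidt decomposition $\sum_i \lambda_i e_i \otimes e_i$. Compressing their measurements to the span of the $e_i$, and transposing Bob's, leads to the following.

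\begin{definition}
A \emph{strategy} consists of a nonzero separable Hilbert space $\Hi$, an injective positive Hilbert--Schmidt operator $\Lambda$ on $\Hi$, and a POVM $(A_{sa})_a$ or $(B_{tb})_b$ for each of Alice's questions $s \in S$ and Bob's questions $t \in T$. All question and answer sets are finite. The correlation produced is
\[p(a,b|s,t) = \tr(A_{sa}\Lambda B_{tb}\Lambda)/\tr(\Lambda^2).\]
We write $C_{qs}(n,m)$ for the set of these correlations when each party has $n$ questions, each with $m$ answers.
\end{definition}

Direct sums show that $C_{qs}(n,m)$ is convex. The space $\Hi$ is the orthogonal sum of the eigenspaces $\Hi_\lambda$ of $\Lambda$, where $0<\lambda \le \|\Lambda\|$, and these are finite dimensional. As $\Lambda$ is injective with dense range, it can be cancelled from either side of an operator identity.

A \emph{game} specifies a set of losing tuples $(a,b,s,t)$. A strategy or correlation is \emph{perfect} if they all have probability zero, which is to say that $A_{sa}\Lambda B_{tb} = 0$ for each of them. We will use two standard consequences of such equations.

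\begin{lemma}\label{lem:sharp}
Let $(A_a)$ and $(B_a)$ be POVMs.
\begin{enumerate}
\item If $A_a \Lambda B_b = 0$ whenever $a \ne b$, then $A_a = B_a$, and these are projections commuting with $\Lambda$.
\item Let $F$ be a projection commuting with $\Lambda$. If $A_a\Lambda(1-F) = 0$ for $a$ in some set $O$, and $A_a \Lambda F = 0$ for $a \notin O$, then every $A_a$ commutes with $F$ and $\sum_{a \in O} A_a = F$.
\end{enumerate}
The second claim also holds with the parties exchanged.
\end{lemma}
\proof
In the first case $A_a\Lambda = A_a \Lambda B_a = \Lambda B_a$. Using the adjoint of this, we get $\Lambda^2A_a = \Lambda B_a \Lambda = A_a \Lambda^2$. So $A_a$ commutes with $\Lambda$, whence $A_a = B_a$ and $A_aA_b = 0$ for $a \ne b$. In the second case, cancelling $\Lambda$ shows that $A_a = FA_aF$ for $a \in O$ and $A_a = (1-F)A_a(1-F)$ otherwise.\qedn

\section{The Hilbert--Schmidt Cone}

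\begin{definition}
The cone $\hs$ consists of the matrices $H_{i,j} = \tr(\rho_i\rho_j)$, where $\rho_1, \ldots, \rho_n$ are positive Hilbert--Schmidt operators on a separable Hilbert space.
\end{definition}

This cone is convex and lies between $\cpsd$ and its closure. The finite dimensional case of the next lemma is well known~\cite{Roberson,SV}.

\begin{lemma}\label{lem:gram}
Let $H$ be a matrix indexed by pairs $(s,a)$. Then $H \in \hs$ and $\sum_{a,b}H_{sa,tb} = 1$ for all $s,t$ if and only if
\[H_{sa,tb} = \tr(M_{sa}\Lambda M_{tb}\Lambda)\]
for some POVMs $(M_{sa})_a$ and some injective positive $\Lambda$ with $\tr(\Lambda^2) = 1$.
\end{lemma}
\proof
Given the POVMs, take $\rho_{sa} = \Lambda^{1/2}M_{sa}\Lambda^{1/2}$. Conversely, let $H$ be the Gram matrix of the $\rho_{sa}$. The sums $\sum_a \rho_{sa}$ are unit vectors with pairwise inner product 1, so they all equal one operator $\Lambda$. Restrict to the orthogonal complement of its kernel. As $0 \le \rho_{sa} \le \Lambda$, there are unique bounded operators $M_{sa} \ge 0$ with $\rho_{sa} = \Lambda^{1/2}M_{sa}\Lambda^{1/2}$, and they sum over $a$ to the identity.\qedn

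So spatial correlations are exactly the $S \times T$ parts of such matrices with questions in the disjoint union $S \sqcup T$. In particular, $C_{qs}(n,m)$ is a linear image of an affine slice of $\hs$.

As in~\cite{Roberson}, a \emph{weak $\mathcal{K}$-homomorphism} from $X$ to $Y$ is a matrix $H \in \mathcal{K}$, indexed by $V(X) \times V(Y)$, with $\sum_{y,y'}H_{xy,x'y'} = 1$ for all $x,x'$, and $H_{xy,x'y'} = 0$ whenever $x \sim x'$ and $y \not\sim y'$. For $\mathcal{K} = \hs$, the lemma says that this amounts to an operator $\Lambda$ and POVMs $(M_{xy})_y$ with
\begin{equation}\label{eqn:hom}
M_{xy}\Lambda M_{x'y'} = 0 \quad \text{if } x \sim x' \text{ and } y \not\sim y'.
\end{equation}
When $\Lambda$ has finite rank this is an entanglement-assisted homomorphism, written $X \earrow Y$. We will write $X \iarrow Y$ if $\Lambda$ can be chosen trace class. This is the physical condition for zero-error coding with an arbitrary shared state, since $\Lambda/\tr(\Lambda)$ plays the role of Bob's reduced state. For example, if $Y$ is the distinguishability graph of a channel, then $K_q \iarrow Y$ says that one use of the channel can carry $q$ messages~\cite{CLMW}.

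In~\cite{Mancinska}, games are converted into channels. We check that the conversion works in infinite dimension.

\begin{lemma}\label{lem:channel}
From a game one can compute an integer $q$ and a graph $Y$ such that, for every $\Lambda$, the game has a perfect strategy using $\Lambda$ if and only if there is a weak $\hs$-homomorphism from $K_q$ to $Y$ using $\Lambda$.
\end{lemma}
\proof
Identify $V(K_q)$ with $S \sqcup T$. The vertices of $Y$ are the pairs $(s,a)$ of a question and an answer to it, and two of them are adjacent unless they have the same question or together form a losing tuple. Given a perfect strategy, let the POVM of vertex $s$ of $K_q$ be that of question $s$, supported on the vertices $(s,a)$. Then~(\ref{eqn:hom}) holds.

Conversely, suppose that~(\ref{eqn:hom}) holds and $\tr(\Lambda^2) = 1$. Put $\rho_{xy} = \Lambda^{1/2}M_{xy}\Lambda^{1/2}$, $\sigma_{xs} = \sum_a \rho_{x(s,a)}$ and $\sigma_s = \sum_x \sigma_{xs}$. For fixed $s$ the $\sigma_{xs}$ are orthogonal. Since positive operators have nonnegative inner products,
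\[\sum_s \|\sigma_s\|_2^2 = \sum_x\sum_s\|\sigma_{xs}\|_2^2 \le \sum_x \Big\|\sum_s \sigma_{xs}\Big\|_2^2 = q.\]
But $\sum_s \sigma_s = q\Lambda$, so by Cauchy--Schwarz equality holds and $\sigma_s = \Lambda$ for all $s$. Equality also makes $\sigma_{xs}$ orthogonal to $\sigma_{xt}$ for $s \ne t$. Thus the operators $\sum_x M_{x(s,a)}$ form a POVM for each $s$. If $(s,a)$ and $(t,b)$ lose together, then $\rho_{x(s,a)}$ is orthogonal to $\rho_{x'(t,b)}$, by~(\ref{eqn:hom}) when $x \ne x'$ and by the above when $x = x'$. So these POVMs form a perfect strategy.\qedn

\section{Presentations}

Here we show that games can impose a large class of relations on a strategy. A \emph{reflection} is a self-adjoint unitary $g$, and we write $\pi(g) = (1+g)/2$ for the projection onto its $+1$ eigenspace.

\begin{definition}
A \emph{presentation} is a finite set of symbols with a finite set of relations. A \emph{model} of it consists of $\Hi$ and $\Lambda$ as in a strategy, and for each symbol a reflection commuting with $\Lambda$, such that the relations hold. There are two kinds of relation.
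\begin{enumerate}
\item A \emph{polynomial relation} $f = 0$, where $f$ is a noncommutative polynomial in the symbols with rational coefficients.
\item A \emph{link}, specified by symbols $e, e'$ and $h_j, h'_j$ for $1 \le j \le \ell$, with $\ell \ge 1$. It holds if there is an operator $v$ with
\[v^*v = \pi(e), \quad vv^* = \pi(e'), \quad v\Lambda = \sqrt2\,\Lambda v, \quad vh_j = h'_jv \ \text{ for all } j.\]
\end{enumerate}
\end{definition}

Note that $v$ maps $\Hi_\lambda$ into $\Hi_{\lambda/\sqrt2}$. To \emph{enlarge} a model is to tensor $\Lambda$ and all the reflections with a finite identity matrix. This gives another model.

\begin{theorem}\label{thm:universal}
From a presentation one can compute a game in which each symbol is a question for both parties, with answers $\pm1$, such that the following hold.
\begin{enumerate}
\item In any perfect strategy the two parties have the same observable for each symbol, and these observables together with $\Lambda$ form a model.
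\item Every model has an enlargement which arises from a perfect strategy in this way.
\end{enumerate}
\end{theorem}

The proof takes up the rest of this section.

\subsection{Polynomial Relations}

A \emph{context} is a relation stating that certain symbols commute, and that their joint eigenvalues lie in a given set of sign vectors. Contexts are enforced by a constraint system game~\cite{CM}. Each party may be asked for a symbol, or for a context, which must be answered with an allowed sign vector. The parties lose if they assign different values to some symbol. By Lemma~\ref{lem:sharp}, in a perfect strategy these measurements are projective, commute with $\Lambda$, and are the same for both parties, and the observable of a symbol is a marginal of the measurement of any context containing it. So the contexts hold. Conversely, in a model the joint spectral projections win perfectly.

Say that some new relations, possibly involving new symbols, \emph{express} a given relation if they imply it, and if every model of the given relation has an enlargement in which the new symbols can be chosen to satisfy them. For instance, if $g_1, \ldots, g_k$ commute and $\phi$ is a $\pm1$ valued function, then a context lets us \emph{name} the reflection $\phi(g_1, \ldots, g_k)$ by a new symbol.

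\begin{lemma}\label{lem:poly}
Every polynomial relation can be expressed by contexts, and these can be computed from it.
\end{lemma}
\proof
We proceed in three steps.

\emph{Anticommutation.} The relation $xz = -zx$ is expressed by the magic square~\cite{Mermin,Peres}. Add symbols $a,d$ commuting with $x,z$, name the products $ax$, $zd$, $az$, $xd$, and add a symbol which names both $(az)(xd)$ and $-(ax)(zd)$. Cancelling $a$ and $d$ gives $zx = -xz$. Conversely, if $x$ and $z$ anticommute, take $a$ and $d$ to be anticommuting Pauli matrices on a new tensor factor $\mathbb{C}^2$.

We may therefore add a \emph{fresh qubit}, meaning two anticommuting symbols $\sX, \sZ$ which commute with all earlier symbols. In any model we then have $\Hi = \mathbb{C}^2 \otimes \Hi'$, where $\sX$ and $\sZ$ are the Pauli matrices, while $\Lambda$ and the earlier symbols act on $\Hi'$ alone.

\emph{Conjugation.} To express $c = aba$ we use a device from~\cite{Slofstra20}. Add a fresh qubit and name the controlled reflections $b \oplus 1$ and $1 \oplus c$, then their product $b \oplus c$, and also $\sX a$. The last two commute if and only if $c = aba$, and we require that they do.

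\emph{Sums.} After clearing denominators, doubling, and inserting terms $1 - 1$, we may assume that $f$ is a sum of $2^k$ terms $w_i$, each of which is a word in the symbols with a sign. We average them as in~\cite{CW}. Add $k$ fresh qubits, let $E_i$ be the projections onto their standard basis, and put
\[W = \sum_i E_i w_i, \qquad \Pi = \prod_{j=1}^k \pi(\sX_j).\]
The unitary $W$ is a product of reflections $1 - 2E_i$ and $1 - E_i + E_ig$, with $g$ a symbol, and all of these can be named. So can $2\Pi - 1$, and by repeated conjugation so can $W(2\Pi-1)W^*$. A last context requires that $\Pi$ and $W\Pi W^*$ be orthogonal. This is equivalent to the vanishing of $\Pi W \Pi = 2^{-k}\Pi f$, and hence to $f = 0$.\qedn

\subsection{Links}

The construction for links is that of~\cite{Mancinska}, with two changes. The flag is allowed to be an arbitrary subspace, and the measurements are made to carry the reflections $h_j$ along with them.

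A link implies that $e$ commutes with each $h_j$ and $e'$ with each $h'_j$, so we add these as polynomial relations. We also add two fresh qubits, so that $\Hi = \mathbb{C}^2 \otimes \mathbb{C}^2 \otimes \Hi'$. Let $c_0,c_1$ be the standard basis of $\mathbb{C}^2$, let $r_k = (c_0 + (-1)^kc_1)/\sqrt2$, and write $[u] = uu^*$. For $i,k \in \{0,1\}$ define
\begin{align*}
C_i &= [c_i] \otimes [c_0] \otimes \pi(e), & N &= [c_0] \otimes [c_1] \otimes \pi(e'),\\
R_k &= [r_k] \otimes [c_0] \otimes \pi(e), & K_j &= 1 \otimes [c_0] \otimes h_j + 1 \otimes [c_1] \otimes h'_j,
\end{align*}
and put $S_i = N + C_i$, $T_k = N + R_k$ and $\epsilon_{ik} = (-1)^{ik}$. Observe that $\langle c_i, r_k\rangle = \epsilon_{ik}/\sqrt2$, and that $K_j$ commutes with $C_i$, $R_k$ and $N$. Using polynomial relations, we name the reflections $2S_i - 1$, $2T_k - 1$ and $K_j$.

Now give Alice questions $(i,j)$ with answers $(\alpha,\kappa) \in \{-1,0,1\} \times \{\pm1\}$, and give Bob questions $k$ with answers $\beta \in \{-1,0,1\}$. The rules involving them are as follows.
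\begin{itemize}
\item Suppose Alice is asked $(i,j)$. If Bob is asked $2S_i-1$, he must answer $+1$ exactly when $\alpha \ne 0$. If he is asked $K_j$, he must answer $\kappa$.
\item If Bob is asked $k$ and Alice is asked $2T_k-1$, she must answer $+1$ exactly when $\beta \ne 0$.
\item If Alice is asked $(i,j)$ and Bob is asked $k$, they lose when $\alpha\beta = -\epsilon_{ik}$.
\end{itemize}

\begin{lemma}\label{lem:link}
Suppose that both parties measure the symbols using reflections which commute with $\Lambda$ and satisfy the polynomial relations just added. Then the new questions can be answered so that the rules are always obeyed if and only if the link holds, by an operator $v$ acting on $\Hi'$.
\end{lemma}
\proof
Suppose the rules are obeyed, and fix $j$. Let $E_i^\alpha$ be Alice's effects for question $(i,j)$, summed over $\kappa$, and let $F_k^\beta$ be Bob's effects. By Lemma~\ref{lem:sharp} we have $E_i^1 + E_i^{-1} = S_i$ and $F_k^1 + F_k^{-1} = T_k$, and the $E_i^\alpha$ commute with $K_j$. Put $A_i = E_i^1 - E_i^{-1}$ and $B_k = F_k^1 - F_k^{-1}$, which are supported on $S_i$ and $T_k$. The last rule says that $E_i^\alpha \Lambda F_k^\beta = 0$ when $\alpha\beta = -\epsilon_{ik}$. By expanding, this is equivalent to the two equations
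\begin{align}
A_i \Lambda T_k &= \epsilon_{ik}\, S_i \Lambda B_k, \label{eqn:one}\\
A_i \Lambda B_k &= \epsilon_{ik}\, S_i \Lambda T_k. \label{eqn:two}
\end{align}

Note that if operators satisfy $U_i = \epsilon_{ik}V_k$ for all $i,k$, then they all vanish. Multiplying~(\ref{eqn:one}) by $N$ on both sides gives $NA_iN\Lambda = \epsilon_{ik}\Lambda NB_kN$, and so $NA_iN = NB_kN = 0$. Next, write $C_iA_iC_i = [c_i] \otimes [c_0] \otimes D_i$ and $R_kB_kR_k = [r_k] \otimes [c_0] \otimes D'_k$. Multiply~(\ref{eqn:one}) by $C_i$ on the left and $R_k$ on the right. As $[c_i][r_k] \ne 0$, we obtain $D_i\Lambda = \epsilon_{ik}\Lambda D'_k$, and so the $D_i$ and $D'_k$ vanish too.

Now let $C = C_0$, $R = R_0$, $a = NA_0C$ and $b = NB_0R$, and note that $CRC = C/2$. We have shown that $A_0 = a + a^*$ and $B_0 = b + b^*$. Comparing blocks in~(\ref{eqn:one}) and~(\ref{eqn:two}) for $i = k = 0$ gives
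\[\Lambda b = a\Lambda R, \qquad \Lambda a = b\Lambda C, \qquad a\Lambda b^* = \Lambda N, \qquad a^*\Lambda b = CR\Lambda.\]
By the first two of these, $\Lambda^2a = aRC\Lambda^2 = a\Lambda^2/2$. So $a$ maps $\Hi_\lambda$ into $\Hi_{\lambda/\sqrt2}$, that is, $a\Lambda = \sqrt2\Lambda a$. The first equation now gives $b = \sqrt2\,aR$. The third becomes $2\Lambda aRa^* = \Lambda N$, and so $aa^* = N$. The fourth becomes $a^*aR = CR$, and multiplying by $C$ on the right gives $a^*a = C$. Finally, $a = \sqrt2\,bC$ does not depend on the $j$ we fixed, so it commutes with every $K_j$. Writing $a = [c_0] \otimes c_1c_0^* \otimes v$, we see that $v$ has all the required properties.

Conversely, given $v$, define
\[a_i = c_0c_i^* \otimes c_1c_0^* \otimes v, \qquad b_k = c_0r_k^* \otimes c_1c_0^* \otimes v,\]
and put $A_i = a_i + a_i^*$ and $B_k = b_k + b_k^*$. Then $A_i^2 = S_i$, $B_k^2 = T_k$, and $A_i$ commutes with every $K_j$. Alice measures $A_i$ and $K_j$ jointly and Bob measures $B_k$, so the first two rules are obeyed. From $v\Lambda = \sqrt2\Lambda v$ and $\langle c_i,r_k\rangle = \epsilon_{ik}/\sqrt2$ we get
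\begin{align*}
a_i\Lambda R_k &= \epsilon_{ik}\Lambda b_k, & a_i^*\Lambda &= \epsilon_{ik}C_i\Lambda b_k^*,\\
a_i\Lambda b_k^* &= \epsilon_{ik}\Lambda N, & a_i^*\Lambda b_k &= \epsilon_{ik}C_iR_k\Lambda.
\end{align*}
The first line gives~(\ref{eqn:one}) and the second gives~(\ref{eqn:two}). Since $K_j$ commutes with $A_i$, the last rule is obeyed for each value of $\kappa$.\qedn

To prove Theorem~\ref{thm:universal}, first add the above symbols and polynomial relations for each link. Then replace all polynomial relations by contexts using Lemma~\ref{lem:poly}. Take the constraint system game of these contexts together with the questions and rules for each link, and let every other tuple win. The first claim of the theorem follows from the two lemmas. So does the second, because the strategy built for a link keeps obeying its rules after further enlargement.\qedn

\section{Computing on the Schmidt Coefficients}

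A \emph{machine} has finitely many control states, some of which are marked, and finitely many stacks, each holding an infinite binary sequence. In one step it reads the control state and the top of each stack, changes state, and pushes, pops or keeps each stack. At the start, two stacks hold the inputs $\theta$ and $y$, and the others hold zeros. The machine \emph{signals} whenever a step ends in a marked state. Two stacks can simulate a tape, so any Turing machine can be put in this form. We always assume that, on every input, the machine runs forever, never signals in two consecutive steps, never pushes onto an input stack, and pops both input stacks infinitely often. This can be arranged by inserting idle steps and copying the inputs bit by bit to other stacks.

We encode a sequence $\theta$ by the point $\bar\theta = \sum_{i \ge 1} 2\theta_i3^{-i}$ of the Cantor set. For $\eta \in \{\frac12, 1\}$, the \emph{score} of an input is
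\[\sigma(\theta,y) = \sum_{0 \le j < n} \eta^j,\]
where $n \le \infty$ is the number of times the machine signals on it.

A \emph{register} is an expression $\frac12(gh+hg)$ in two symbols. In any model it is a self-adjoint contraction commuting with $\Lambda$. Conversely, if $x$ is such a contraction, then $1 \otimes x$ is the register given by the reflections
\begin{equation}\label{eqn:register}
g = \sZ \otimes 1, \qquad h = \sZ \otimes x + \sX \otimes \sqrt{1-x^2}.
\end{equation}

\begin{lemma}\label{lem:machine}
From a machine and $\eta \in \{\frac12,1\}$ one can compute a presentation, with distinguished registers $Q_0,Q_1,Q_2,Q_3$, such that the following hold.
\begin{enumerate}
\item For every model there is a nonempty countable family of numbers $\lambda_\xi > 0$ and inputs $(\theta_\xi,y_\xi)$ with
\begin{align*}
\tr(\Lambda^2Q_k) &= \sum_\xi \lambda_\xi^2\,\bar\theta_\xi^{\,k} \quad \text{for } k = 0,1,2,\\
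\tr(\Lambda^2Q_3) &= \sum_\xi \lambda_\xi^2\,\sigma(\theta_\xi,y_\xi).
\end{align*}
\item If $\sigma(\theta,y) < \infty$, then there is a model for which these equations hold with every $(\theta_\xi,y_\xi)$ equal to $(\theta,y)$. If the machine signals finitely often on this input, then $\Lambda$ can be taken trace class.
\end{enumerate}
\end{lemma}
\proof
\emph{The dynamics.} Following Moore~\cite{Moore}, we represent a configuration $c$ of the machine by a point of a cube, coding each stack as above and the control states by distinct rationals in $[0,1]$. The top bit of a stack tells us which of $[0,\frac13]$ and $[\frac23,1]$ contains its code. Pushing a bit $b$ is the map $x \mapsto (x+2b)/3$, and popping it is the inverse. Thus one step is a map $\Phi$, defined on a finite disjoint union of closed rational boxes and affine on each. In an \emph{initial} configuration we allow the two input coordinates to be any numbers in $[0,1]$. If $\Phi$ can be applied to it forever, then all the ternary digits of these numbers are eventually read. So they are the codes of some $\theta$ and $y$, and the orbit is the computation on that input.

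A \emph{position} is a point $z = (u,r,w,t,c) \in [0,1]^d$ with $u,r \in \{0,1\}$. It is initial if $u = r = 0$, $w = t = 1$, and $c$ is initial. The moves from $z$ are as follows.
\begin{itemize}
\item If $u = 0$, move to $(u',0,w/2,t',\Phi(c))$. Here $u' = 1$ if this step of the machine signals and $u' = 0$ otherwise, while $t' = \eta t$ if $r = 1$ and $t' = t$ otherwise.
\item If $u = 1$, move to $(0,1,2w,t,c)$ when $2w = t$, and to $(1,0,2w,t,c)$ when $4w \le t$.
\end{itemize}
In words, the weight $w$ is halved at each step of the machine. After a signal the machine pauses while $w$ doubles until it reaches the target $t$, and at that moment $r = 1$. The set of moves is a finite union of rational polytopes in $[0,1]^{2d}$.

In any run from an initial position, $w$ and $t$ are powers of 2. Since signals are never consecutive, we also have $2w \le t$ whenever $u = 1$. So there is at most one move from each position reached, and every pause ends. An infinite run $z_0, z_1, \ldots$ therefore follows the computation on some input $(\theta,y)$. The successive positions with $r = 1$ have weights $1, \eta, \eta^2, \ldots$, one for each signal. Between them the weights fall and rise geometrically, so
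\begin{equation}\label{eqn:weights}
\sum_n r_nw_n = \sigma(\theta,y), \qquad \sum_n w_n \le 2 + 3\sigma(\theta,y).
\end{equation}

\emph{The presentation.} We take two $d$-tuples of registers, $\hat z = (\hat u,\hat r,\hat w,\hat t,\hat c)$ and $\hat z^+$, and five projections $J_0, \ldots, J_4$ of the form $\pi(g)$. We impose the following.
\begin{enumerate}
\item[(a)] The $2d$ registers commute, and each joint eigenvalue of $(\hat z,\hat z^+)$ is a move.
\item[(b)] The $J_i$ sum to 1. The projection $J_0$ commutes with $\hat z$, and on its range every joint eigenvalue of $\hat z$ is an initial position.
\item[(c)] There are links $v_1, \ldots, v_4$ with $v_iv_i^* = J_i$, $v_1^*v_1 = 1$, and $v_i^*v_i = \hat u$ for $i \ge 2$. Each intertwines the symbols of $\hat z^+$ with those of $\hat z$, so that $v_i\hat z^+ = \hat zv_i$ coordinatewise.
\item[(d)] $Q_3 = \hat r$ and $Q_k = J_0\hat x^k$ for $k = 0,1,2$, where $\hat x$ is the coordinate of $\hat c$ holding the first input.
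\end{enumerate}
Conditions (a) and (b) can be written as polynomial relations. For (a), introduce a projection $E$ for each polytope, with these projections summing to 1 and commuting with the $2d$ registers. For each affine inequality $\varphi \ge 0$ defining the polytope, add the relation $E\,\varphi(\hat z,\hat z^+) = Ls^2$, where $s$ is a new register and $L$ is an integer bounding $\varphi$ on the cube. Condition (b) is handled in the same way.

\emph{Proof of the first claim.} Consider a model. Choose an orthonormal basis of the range of $J_0$ consisting of joint eigenvectors $\xi$ of $\Lambda$ and $\hat z$, and let $\Lambda\xi = \lambda_\xi\xi$. We call $\xi$ its own descendant at time 0.

Suppose that $\zeta$ is a descendant of $\xi$ at time $n$. Assume inductively that it is a unit eigenvector of $\Lambda$ with eigenvalue $2^{-n/2}\lambda_\xi$, and of $\hat z$ with eigenvalue a position $z_n$ reached in $n$ moves from the initial position of $\xi$. The tuple $\hat z^+$ acts on the finite dimensional joint eigenspace of $(\Lambda,\hat z)$ containing $\zeta$. By (a) there is a move from $z_n$, say to $z_{n+1}$. It is the only move, so $\hat z^+\zeta = z_{n+1}\zeta$. The descendants of $\xi$ at time $n+1$ are defined to be the vectors $v_1\zeta$, together with $v_2\zeta, v_3\zeta, v_4\zeta$ when $u_n = 1$. (If $u_n = 0$, the latter three are zero.) By (c) they satisfy the inductive assumption.

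Hence the run of $\xi$ is infinite, and follows the computation on an input $(\theta_\xi,y_\xi)$. At each move the squared eigenvalue of $\Lambda$ is halved, while the number of descendants is multiplied by 4 if $u_n = 1$ and by 1 otherwise. This is exactly how $w$ changes. So the squared eigenvalues of the descendants of $\xi$ at time $n$ sum to $\lambda_\xi^2w_n$.

The descendants of all the $\xi$ are orthonormal, since the $v_i$ are partial isometries whose ranges are orthogonal to each other and to that of $J_0$. The key point is that they also span $\Hi$. Indeed,
\[\Hi_\lambda = J_0\Hi_\lambda \oplus \bigoplus_{i=1}^4 v_i\Hi_{\sqrt2\lambda},\]
and $\Hi_\lambda = 0$ for $\lambda > \|\Lambda\|$, so this follows by downward induction on $\lambda$. In particular there is at least one $\xi$. Computing the traces in this basis and using~(\ref{eqn:weights}) gives the stated equations.

\emph{Proof of the second claim.} Let $z_0,z_1,\ldots$ be the run on $(\theta,y)$. Put $m_0 = 1$ and $m_{n+1} = 4^{u_n}m_n$, and let $\Hi = \bigoplus_n \mathbb{C}^{m_n}$. On the $n$th summand let $\Lambda$, $\hat z$ and $\hat z^+$ be the scalars $2^{-n/2}$, $z_n$ and $z_{n+1}$. If $u_n = 0$, let $v_1$ identify this summand with the next one, and let the other $v_i$ vanish on it. If $u_n = 1$, let $v_1, \ldots, v_4$ identify it with four orthogonal quarters of the next one. Let $J_0$ project onto the first summand, and let $J_i = v_iv_i^*$ for $i \ge 1$. The auxiliary projections and registers can be chosen scalar on each summand. Tensoring with $\mathbb{C}^2$ and realizing all registers by~(\ref{eqn:register}) gives a model, since $\sum_n 2^{-n}m_n = \sum_n w_n$ is finite by~(\ref{eqn:weights}). If there are finitely many signals, then $m_n$ is eventually constant and $\Lambda$ is trace class.\qedn

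\section{The Cone Is Not Borel}

We recall some facts from~\cite{Kechris,Rogers}. A set $\mathcal{A}$ of integers or of binary sequences is $\Sigma^1_1$ if it is defined by an existential quantifier over infinite sequences followed by an arithmetical condition. Some $\Sigma^1_1$ set of sequences is not Borel, for example the set of codes of trees on $\mathbb{N}$ with an infinite branch. Every $\Sigma^1_1$ set of sequences has the form
\[\mathcal{A} = \{\theta : \exists y \in \{0,1\}^{\mathbb{N}} \ \forall j \ \exists n \ P(j,n,\theta,y)\},\]
where $P$ is decidable given oracles for $\theta$ and $y$. A machine can search for a suitable $n$ for each $j$ in turn, and signal whenever it succeeds. Then $\theta \in \mathcal{A}$ if and only if the machine signals infinitely often on $(\theta,y)$ for some $y$. This use of recurrence is familiar from~\cite{Harel}.

\begin{theorem}\label{thm:analytic}
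Let $\mathcal{A} \subseteq \{0,1\}^{\mathbb{N}}$ be $\Sigma^1_1$. There is a game, and there are linear functions $f_0, \ldots, f_3$ of a correlation with integer coefficients, such that for every real $x$ the following are equivalent:
\begin{enumerate}
\item $x = \bar\theta$ for some $\theta \in \mathcal{A}$;
\item some perfect spatial correlation $p$ satisfies
\begin{equation}\label{eqn:slice}
f_3(p) = 2f_0(p), \qquad f_2(p) - 2xf_1(p) + x^2f_0(p) = 0.
\end{equation}
\end{enumerate}
\end{theorem}
\proof
Apply Lemma~\ref{lem:machine} to the above machine with $\eta = \frac12$, and then apply Theorem~\ref{thm:universal}. Every score is at most 2, with equality exactly when there are infinitely many signals. If $Q_k = \frac12(gh+hg)$, define $f_k(p) = \sum_{a,b = \pm1} ab\,p(a,b|g,h)$. In a perfect strategy $g$ and $h$ commute with $\Lambda$, so $f_k(p) = \tr(\Lambda^2Q_k)/\tr(\Lambda^2)$. This ratio is unchanged by enlargement. The equations~(\ref{eqn:slice}) thus read
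\[\sum_\xi \lambda_\xi^2\big(2 - \sigma(\theta_\xi,y_\xi)\big) = 0, \qquad \sum_\xi \lambda_\xi^2(\bar\theta_\xi - x)^2 = 0.\]
All terms are nonnegative. So if the equations hold, then any $\xi$ has $\theta_\xi \in \mathcal{A}$ and $\bar\theta_\xi = x$. Conversely, if $\theta \in \mathcal{A}$, choose $y$ with $\sigma(\theta,y) = 2$ and use the second claims of Lemma~\ref{lem:machine} and Theorem~\ref{thm:universal}.\qedn

This exhibits a set which is not Borel as a projection. Projections of Borel sets need not be Borel in general, but convexity rules this out.

\begin{lemma}\label{lem:convex}
Let $B \subseteq \mathbb{R} \times \mathbb{R}^k$ be Borel, and suppose that $\{p : (x,p) \in B\}$ is convex for every $x$. Then the projection of $B$ to $\mathbb{R}$ is Borel.
\end{lemma}
\proof
By the Arsenin--Kunugui theorem~\cite[Theorem 18.18]{Kechris}, if a Borel subset of a product of two Polish spaces has $\sigma$-compact sections over the first factor, then its projection to that factor is Borel. The sections of $B$ along the last coordinate are intervals, and so are $\sigma$-compact. Thus the projection of $B$ to $\mathbb{R} \times \mathbb{R}^{k-1}$ is Borel. Its sections over $\mathbb{R}$ are again convex, and we conclude by induction.\qedn

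We can now prove our main result.

\begin{theorem}\label{thm:borel}
For all sufficiently large $n$ and $m$, neither $C_{qs}(n,m)$ nor the set of $n \times n$ matrices in $\hs$ is Borel.
\end{theorem}
\proof
Apply Theorem~\ref{thm:analytic} to a set $\mathcal{A}$ which is not Borel. By adding answers that always lose, and questions on which the other answers always win, we may give the game any larger numbers $n$ and $m$ of questions and answers. Let $B$ consist of the pairs $(x,p)$ such that $p \in C_{qs}(n,m)$ is perfect and satisfies~(\ref{eqn:slice}). For fixed $x$ these conditions are linear in $p$, so the sections of $B$ are convex. If $C_{qs}(n,m)$ were Borel then $B$ would be too, and by Lemma~\ref{lem:convex} so would $\{\bar\theta : \theta \in \mathcal{A}\}$. This is a contradiction, as $\theta \mapsto \bar\theta$ is continuous and injective.

For the cone, use instead the pairs $(x,H)$, where $H$ is as in Lemma~\ref{lem:gram} and its $S \times T$ part is perfect and satisfies~(\ref{eqn:slice}). The same argument applies, and larger sizes follow by adding zero rows and columns.\qedn

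Both sets are continuous images of Polish spaces, so they are analytic sets which are not Borel. The effective version of this statement is the following.

\begin{theorem}\label{thm:sigma11}
For all sufficiently large fixed $n$ and $m$, it is $\Sigma^1_1$-complete to decide whether a finite system of rational linear equations has a solution in $C_{qs}(n,m)$. The same holds for solutions among the $n \times n$ matrices in $\hs$.
\end{theorem}
\proof
A solution is witnessed by the matrix entries of finitely many operators on $\ell^2$. Positivity, finiteness of the Hilbert--Schmidt norms, and the equations on the Gram matrix are all arithmetical conditions on these entries. So both problems are $\Sigma^1_1$. For hardness, let $D \subseteq \mathbb{N}$ be $\Sigma^1_1$-complete, and let $\mathcal{A}$ consist of the sequences $1^e000\cdots$ with $e \in D$. By Theorem~\ref{thm:analytic}, we have $e \in D$ if and only if some perfect correlation satisfies~(\ref{eqn:slice}) for the rational number $x = 1 - 3^{-e}$. Lemma~\ref{lem:gram} transfers this to the cone.\qedn

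Theorem~\ref{thm:borel} also shows that, in one fixed scenario, no rate of decay of the Schmidt coefficients is enough to produce all spatial correlations.

\begin{corollary}\label{cor:entropy}
Let $n,m$ be as in Theorem~\ref{thm:borel}, and let $\delta_k > 0$ tend to zero. There is a correlation in $C_{qs}(n,m)$ which cannot be produced by any pure state whose Schmidt coefficients $\lambda_1 \ge \lambda_2 \ge \cdots$ satisfy $\sum_{i > k}\lambda_i^2 = O(\delta_k)$. In particular, some correlation in $C_{qs}(n,m)$ requires infinite entanglement entropy.
\end{corollary}
\proof
Fix an integer $L$, and consider strategies on $\ell^2$ in which $\Lambda$ is diagonal, possibly with a kernel, with $\tr(\Lambda^2) = 1$ and $\sum_{i>k}\lambda_i^2 \le L\delta_k$ for all $k \ge 1$. Any sequence of them has a subsequence along which $\Lambda$ converges in Hilbert--Schmidt norm and the POVMs converge weakly. Approximating $\Lambda$ by finite rank operators shows that the correlations converge to that of the limit. So these strategies produce a compact set of correlations. The union over $L$ is Borel, and hence is not all of $C_{qs}(n,m)$. Finally, since $\lambda_i^2 \le 1/i$, a state of entropy $E$ has $\sum_{i>k}\lambda_i^2 \le E/\log(k+1)$.\qedn

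\section{Returning to Homomorphisms}

We now consider problems defined by zero constraints alone. A single link is already enough to require infinite entanglement.

\begin{theorem}\label{thm:infinite}
There is a game which has a perfect spatial strategy but no perfect finite dimensional strategy. There are also an integer $q$ and a graph $Y$ such that $K_q \iarrow Y$ holds but $K_q \earrow Y$ does not.
\end{theorem}
\proof
Take symbols $e$ and $e'$, the relation $e = 1$, and one link with $\ell = 1$ and $h_1 = h'_1 = e$. In any model $v$ is an isometry, so whenever $\lambda$ is an eigenvalue of $\Lambda$, so is $\lambda/\sqrt2$. Thus every model is infinite dimensional. On the other hand, the unilateral shift $v$ on $\ell^2$ and the trace class operator $\Lambda = \operatorname{diag}(2^{-n/2})$ give a model. Now apply Theorem~\ref{thm:universal} and Lemma~\ref{lem:channel}.\qedn

The states used here are two-mode squeezed vacuum states, tensored with finitely many maximally entangled qubit pairs.

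The relation $\earrow$ is recursively enumerable, since feasibility in each fixed dimension is decidable. Its infinite dimensional analogs are exactly one level harder.

\begin{theorem}\label{thm:sigma2}
Each of the following problems is $\Sigma^0_2$-complete:
\begin{enumerate}
\item whether a given game has a perfect spatial strategy;
\item whether there is a weak $\hs$-homomorphism from $X$ to $Y$;
\item whether $X \iarrow Y$.
\end{enumerate}
The last two remain so when $X$ is a complete graph.
\end{theorem}
\proof
It is $\Sigma^0_2$-complete to decide whether a given recursively enumerable set is finite~\cite{Rogers}. Take a machine which, whatever its inputs, signals once for each element of the set, and apply Lemma~\ref{lem:machine} with $\eta = 1$. If the set is finite, there is a model with $\Lambda$ trace class. If it is infinite, then every score is infinite, and any model would have $\tr(\Lambda^2) \ge \tr(\Lambda^2Q_3) = \infty$. So there is no model. By Theorem~\ref{thm:universal} and Lemma~\ref{lem:channel}, all three problems are $\Sigma^0_2$-hard.

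For the upper bound, note that each problem asks for finitely many POVMs and a positive $\Lambda \ne 0$ with $\tr(\Lambda^k) < \infty$, where $k$ is 1 or 2, such that $M\Lambda M' = 0$ for certain pairs $(M,M')$ of effects. We need not require $\Lambda$ to be injective, as we can compress to its support. We claim that a solution exists if and only if there is an integer $L$ such that, for every $n \ge 1$, there are POVMs on $\mathbb{C}^n$ and a diagonal matrix $\Lambda_n$ with entries $1 = \lambda_1 \ge \cdots \ge \lambda_n \ge 0$ satisfying
\[\sum_i\lambda_i^k \le L \qquad \text{and} \qquad \|M\Lambda_nM'\|^k \le L/n \ \text{ for the given pairs.}\]
For fixed $L$ and $n$ this is decidable by Tarski's theorem, so the claim will finish the proof.

Given a solution, scale it so that $\|\Lambda\| = 1$, and take $L \ge \tr(\Lambda^k)$. Compress to the first $n$ eigenvectors of $\Lambda$, extending $\Lambda$ by zero if there are too few. This changes each product $M\Lambda M'$ from zero to a matrix of norm at most $\lambda_{n+1} \le (L/n)^{1/k}$, as required. Conversely, given the approximate solutions, extend each $\Lambda_n$ by zero and each POVM arbitrarily to $\ell^2$. Pass to a subsequence along which all matrix entries converge. The POVMs converge weakly to POVMs. As $\lambda_i \le (L/i)^{1/k}$, the $\Lambda_n$ converge in norm to a compact operator $\Lambda$ with $\|\Lambda\| = 1$ and $\tr(\Lambda^k) \le L$. By compactness the products converge weakly, and so $M\Lambda M' = 0$ in the limit.\qedn

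\section{Discussion}

Passing from matrices to Hilbert--Schmidt operators looks like a mild change to the cone $\cpsd$, and it has no effect on the closure. We have seen that it nevertheless takes us out of the Borel sets. Since $C_{qs}$ lies between $C_q$ and its closure, this also gives another proof that $C_q$ is not closed.

The contrast between Theorems~\ref{thm:sigma11} and~\ref{thm:sigma2} has a simple source. In Lemma~\ref{lem:machine}, a long search moves a fixed amount of weight onto very many small Schmidt coefficients, much as in embezzlement of entanglement~\cite{vDH}. As the search grows longer, this weight escapes to infinity. Zero constraints survive the loss, which is why a compactness argument applies to them. The first equation of~(\ref{eqn:slice}) detects it.

\subsection{Strong Homomorphisms}

A strong homomorphism must also satisfy $H_{xy,xy'} = 0$ for $y \ne y'$. By Lemma~\ref{lem:sharp} its POVMs then commute with $\Lambda$, and restricting to an eigenspace gives a finite dimensional solution (compare~\cite{KPS}). So strong $\hs$-homomorphisms are just quantum homomorphisms. Over $\hs$, the strong and weak relations of~\cite{Roberson} therefore differ even in their logical complexity: the first is recursively enumerable and the second is $\Sigma^0_2$-complete.

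\subsection{Open Questions}

Our games are explicit, but they are large and we have not tried to count their questions. What is the smallest $n$ for which the $n \times n$ part of $\hs$ is not Borel?\\

Theorem~\ref{thm:sigma11} concerns affine subspaces, and does not control the coordinates of a correlation which the equations leave free. Is it also $\Sigma^1_1$-complete to decide whether a single rational correlation is spatial?\\

Theorem~\ref{thm:infinite} concerns one use of a channel. It was recently shown that the entanglement-assisted Shannon capacity can be smaller than the Lov\'asz theta function~\cite{theta}. We do not know whether states of infinite Schmidt rank can increase this capacity.

\begin{thebibliography}{99}

\bibitem{CW} A.~M. Childs and N.~Wiebe. Hamiltonian simulation using linear combinations of unitary operations. \emph{Quantum Inf. Comput.} 12, 2012.

\bibitem{CM} R.~Cleve and R.~Mittal. Characterization of binary constraint system games. In \emph{Proc. ICALP}, 2014.

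\bibitem{CS} A.~Coladangelo and J.~Stark. An inherently infinite-dimensional quantum correlation. \emph{Nat. Commun.} 11, 2020.

\bibitem{CLMW} T.~S. Cubitt, D.~Leung, W.~Matthews, and A.~Winter. Improving zero-error classical communication with entanglement. \emph{Phys. Rev. Lett.} 104, 2010.

\bibitem{vDH} W.~van Dam and P.~Hayden. Universal entanglement transformations without communication. \emph{Phys. Rev. A} 67, 2003.

\bibitem{DPP} K.~Dykema, V.~I. Paulsen, and J.~Prakash. Non-closure of the set of quantum correlations via graphs. \emph{Comm. Math. Phys.} 365, 2019.

\bibitem{theta} Entanglement-assisted Shannon capacity can be smaller than the Lov\'asz theta function. Preprint, arXiv:2612.15316, 2026.

\bibitem{FMS} H.~Fu, C.~A. Miller, and W.~Slofstra. The membership problem for constant-sized quantum correlations is undecidable. arXiv:2101.11087, 2021.

\bibitem{Harel} D.~Harel. Effective transformations on infinite trees, with applications to high undecidability, dominoes, and fairness. \emph{J. ACM} 33, 1986.

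\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathrm{MIP}^* = \mathrm{RE}$. arXiv:2001.04383, 2020.

\bibitem{Kechris} A.~S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{KPS} S.-J. Kim, V.~I. Paulsen, and C.~Schafhauser. A synchronous game for binary constraint systems. \emph{J. Math. Phys.} 59, 2018.

\bibitem{Lalonde} O.~Lalonde. Maximally entangled states are not complete for pseudo-telepathy. arXiv:2608.05378, 2026.

\bibitem{LP} M.~Laurent and T.~Piovesan. Conic approach to quantum graph parameters using linear optimization over the completely positive semidefinite cone. \emph{SIAM J. Optim.} 25, 2015.

\bibitem{Mancinska} L.~Man\v{c}inska. The right entanglement for perfect nonlocality and zero-error communication. arXiv:2610.06512, 2026.

\bibitem{Mermin} N.~D. Mermin. Simple unified form for the major no-hidden-variables theorems. \emph{Phys. Rev. Lett.} 65, 1990.

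\bibitem{Moore} C.~Moore. Unpredictability and undecidability in dynamical systems. \emph{Phys. Rev. Lett.} 64, 1990.

\bibitem{MNY} H.~Mousavi, S.~S. Nezhadi, and H.~Yuen. Nonlocal games, compression theorems, and the arithmetical hierarchy. In \emph{Proc. STOC}, 2022.

\bibitem{Peres} A.~Peres. Incompatible results of quantum measurements. \emph{Phys. Lett. A} 151, 1990.

\bibitem{Roberson} D.~E. Roberson. Conic formulations of graph homomorphisms. \emph{J. Algebraic Combin.} 43, 2016.

\bibitem{Rogers} H.~Rogers, Jr. \emph{Theory of Recursive Functions and Effective Computability}. McGraw-Hill, 1967.

\bibitem{SV} J.~Sikora and A.~Varvitsiotis. Linear conic formulations for two-party correlations and values of nonlocal games. \emph{Math. Program.} 162, 2017.

\bibitem{Slofstra19} W.~Slofstra. The set of quantum correlations is not closed. \emph{Forum Math. Pi} 7, 2019.

\bibitem{Slofstra20} W.~Slofstra. Tsirelson's problem and an embedding theorem for groups arising from non-local games. \emph{J. Amer. Math. Soc.} 33, 2020.

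\end{thebibliography}

\end{document}
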